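\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\p}{\partial}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Legendre transformations of Frobenius manifolds and the number of
plane curves of large genus}
\author{Claude}
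\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a semisimple Frobenius manifold obtained by a Legendre-type transformation,
we find the large genus asymptotics of the free energies near a point where the
Legendre field ceases to be invertible. We deduce an asymptotic formula for the
number of plane curves of degree $d$ and genus $g$ through $3d-1+g$ points,
uniformly for $g$ up to a small constant times $d$. In this range the fixed genus
law of Di Francesco and Itzykson remains true precisely when $g=o(d^{1/3})$.
\end{abstract}

\tableofcontents

\section{Introduction}

Frobenius manifolds, which Dubrovin introduced in \cite{Du}, have been connected
with the enumeration of curves from the beginning. The WDVV equations yield
Kontsevich's recursion for rational plane curves \cite{KM}, and the formula of
Givental and Teleman \cite{Gi,Te} reconstructs the free energies $\cF_g$ of all
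genera from a semisimple Frobenius manifold. These tools compute the number
$N_{g,d}$ of irreducible plane curves of degree $d$ and geometric genus $g$ through
$3d-1+g$ general points, but they do not readily show how large it is.
Di Francesco and Itzykson \cite{DI} conjectured that for fixed $g$
\begin{equation}\label{DFI}
 \frac{N_{g,d}}{(3d-1+g)!}\sim A_g\,\rme^{-dx_0}d^{(5g-7)/2},\qquad d\to\infty,
\end{equation}
with $x_0$ independent of $g$. The cases $g=0,1$ were settled by Tian and Wei
\cite{TW}, building on work of Zinger \cite{Zi}. Guo, Tian and Xu \cite{GTX}
recently obtained complete asymptotic expansions in every fixed genus. These results
leave open what happens when $g$ grows with $d$. The analogous problem for
triangulations was solved, up to a subexponential factor, by Budzinski and Louf
\cite{BL}. They use a quadratic recursion of which no counterpart is known for
$N_{g,d}$.

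Behind this problem lies that of the behaviour of $\cF_g$ as $g\to\infty$. String
theory predicts growth like $\Gamma(2g-\frac52)\cA^{-2g}$, where $\cA$ is a period.
For matrix models the constant in front was derived heuristically by Mari\~no,
Schiappa and Weiss \cite{MSW}. Precise large genus asymptotics have been proved for
Weil--Petersson volumes \cite{MZ} and for intersection numbers of $\psi$-classes
\cite{Ag,EGGGL,GYZ}. For a general semisimple theory, the best result known to us is
the upper bound $K^g(2g)!$ of Borot, Eynard and Giacchetto \cite{BEG}. The difficulty
is that the terms of Givental's formula cancel to an extent that is exponential in
$g$, so that termwise estimates do not see the value of $\cA$.

Our approach uses Legendre-type transformations. They were defined in \cite{Du} and
generalized by Strachan and Stedman \cite{SS}. Such a transformation keeps the
multiplication and the Euler vector field, and changes the metric by means of a vector
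field $B$, the Legendre field. Yang \cite{Ya} for flat $B$, and Liu, Qu and Zhang
\cite{LQZ} for quasi-homogeneous $B$ in general, proved that in the semisimple case the
two manifolds have a common tau function. Their hierarchies differ in the choice of
the flow that serves as the spatial derivative. We take from \cite{LQZ} the point of
view that the unity is one Legendre field among many, while the rest of the structure
is shared. The free energies can then become singular merely because the Legendre
field stops being invertible, and we call the simplest such point a \emph{fold}. The
singularity of Kontsevich's potential is a fold. This agrees with Guzzetti's result
\cite{Gu} that it is a singularity of the passage from canonical to flat coordinates.

In this paper we prove the predicted large genus asymptotics, with its constant,
near any fold of a semisimple Frobenius manifold (Theorem \ref{thm:genus}). The shared
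part of the structure is regular at the fold. A change of the spectral parameter
brings the part that depends on $B$ to the normal form associated with the
Painlev\'e I equation, and this removes the exponential cancellations. For the
projective plane we obtain a constant $\theta_0>0$ and functions $\cA(x),\cC(x)$,
defined by the quantum cohomology, such that
\[
 \frac{N_{g,d}}{(3d-1+g)!}=
 \frac{\cC(x)\,\Gamma(2g-\frac52)\,\cA(x)^{2-2g}\,\rme^{-dx}}
      {4\pi^2\sqrt{30(g-1)\,|(\log\cA)''(x)|}}\,
 \bigl(1+O(g^{-1/2})\bigr),\qquad
 \frac{\cA'(x)}{\cA(x)}=-\frac{d}{2g-2},
\]
uniformly for $2\le g\le\theta_0d$ (Theorem \ref{thm:plane}). It follows that in this
range \eqref{DFI} holds if and only if $g=o(d^{1/3})$ (Corollary \ref{cor}). We do not
compute $\theta_0$, and we do not treat larger ratios $g/d$.

The material is arranged in the following way. In Sect.\,2 we describe how the free
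energies depend on the Legendre field, and construct the normal form at a fold.
Sect.\,3 contains estimates for sums over graphs and for intersection numbers. In
Sect.\,4 we prove the large genus asymptotics, and in Sect.\,5 we apply it to plane
curves. Sect.\,6 lists some remaining questions. Throughout, $K$ denotes a positive
constant that may change from line to line. It never depends on the genus, the degree,
or the number or values of the summation indices.

\section{Legendre transformations and the free energies}

\subsection{Local data}

For $\bk=(k_1,\dots,k_n)$ put $|\bk|=\sum k_j$ and
\[
 \br{\bk}_h=\prod_{j=1}^n(2k_j+1)!!\int_{\overline{\mathcal M}_{h,n}}
 \psi_1^{k_1}\cdots\psi_n^{k_n},\qquad \chi=2h-2+n .
\]
These numbers are nonnegative. We set them equal to zero unless $\chi>0$, all
$k_j\ge0$, and $|\bk|=3h-3+n$. The Witten--Kontsevich theorem \cite{Ko}, in the form
given in \cite{DVV}, says that $\br{0,0,0}_0=1$, $\br{1}_1=\frac18$, and for $\chi\ge2$
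\begin{equation}\label{DVV}
\begin{split}
 \br{k,\bl}_h={}&\sum_j(2l_j+1)\br{k+l_j-1,\bl\setminus l_j}_h\\
 &+\frac12\sum_{k'+k''=k-2}\Bigl(\br{k',k'',\bl}_{h-1}
 +\sum_{h'+h''=h,\ \bl'\sqcup\bl''=\bl}\br{k',\bl'}_{h'}\br{k'',\bl''}_{h''}\Bigr).
\end{split}
\end{equation}

\begin{defn}
Local data $(S,W)$ of rank $N$ consist of power series
\[
 S_i(z)=\sum_{k\ge1}S_{i,k}z^{2k+1},\qquad
 W_{ij}(z,z')=\sum_{k,l\ge0}W^{ij}_{kl}z^{2k+1}z'^{\,2l+1},\qquad 1\le i,j\le N,
\]
with $S_{i,1}\ne0$ and $W_{ij}(z,z')=W_{ji}(z',z)$.
\end{defn}

We call $i$ a colour, and define the vertex weights by the finite sums
\begin{equation}\label{vertex}
 \br{\bk}_{h,i}=\sum_{m\ge0}\frac{(-1)^m}{m!\,(3S_{i,1})^{\chi+m}}
 \sum_{l_1,\dots,l_m\ge2}\br{\bk,\bl}_h\,S_{i,l_1}\cdots S_{i,l_m}.
\end{equation}
For $g\ge2$ the free energy of the local data is
\begin{equation}\label{graphsum}
 \cF_g(S,W)=\sum_G\frac1{|\Aut G|}\sum_{i,k}\ \prod_{\text{edges}}W^{ii'}_{kk'}
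 \prod_{\text{vertices }v}\br{\bk_v}_{h_v,i_v}.
\end{equation}
Here $G$ runs over the connected stable graphs of genus $g$ without legs. A vertex $v$
has genus $h_v$, valence $n_v$, and $\chi_v=2h_v-2+n_v\ge1$. The inner sum runs over
all assignments of a colour $i_v$ to each vertex and an integer $k\ge0$ to each
half-edge. If $G$ has $\ell$ edges, then
\begin{equation}\label{euler}
 \sum_v\chi_v=2g-2,\qquad \sum_v(5h_v-5+2n_v)=5g-5-\ell .
\end{equation}

An odd series $\phi(w)$ with $\phi'(0)\ne0$ acts on local data by the substitution
$z=\phi(w)$ in the variables of colour $1$. Thus $\tilde S_1=S_1\circ\phi$,
$\tilde W_{1j}(w,z')=W_{1j}(\phi(w),z')$ for $j\neq1$, and
\begin{equation}\label{Wtransf}
 \tilde W_{11}(w,w')=W_{11}(\phi(w),\phi(w'))
 +\frac12\log\frac{(\phi(w)-\phi(w'))(w+w')}{(\phi(w)+\phi(w'))(w-w')}.
\end{equation}
The other series are unchanged. The next lemma is the coordinate independence of the
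topological recursion \cite{EO,DOSS}. We derive it from the Virasoro constraints, in the
spirit of \cite{Al}.

\begin{lem}\label{lem:inv}
For $g\ge2$ we have $\cF_g(\tilde S,\tilde W)=\cF_g(S,W)$.
\end{lem}

\begin{proof}
Let
$\log\tau=\sum\frac{\hbar^{h-1}}{n!}\br{\bk}_h\prod_j(q_{k_j}+\frac13\delta_{k_j1})$ and
$\p_k=\p/\p q_k$. The recursion \eqref{DVV} shows that $\tau$ is annihilated by
\[
 L_m=\sum_{k\ge0}(2k+1)q_k\p_{k+m}+\frac\hbar2\sum_{k+l=m-1}\p_k\p_l
 +\frac{\delta_{m0}}8,\qquad m\ge0 .
\]
By the dilaton equation, \eqref{vertex} is the derivative $\p_{k_1}\cdots\p_{k_n}$ of
the genus $h$ part of $\log\tau$ at $q_0=0$, $q_k=-S_{i,k}$. By Wick's formula,
\eqref{graphsum} is therefore the coefficient of $\hbar^{g-1}$ in $\log Z$ at
$q_{i,0}=0$, $q_{i,k}=-S_{i,k}$, where
\[
 Z=\exp\Bigl(\frac\hbar2\sum W^{ij}_{kl}\p_{i,k}\p_{j,l}\Bigr)\prod_{i=1}^N\tau(q_i).
\]
Conjugation by the exponential replaces $q_{1,k}$ with
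$q_{1,k}+\hbar\sum W^{1j}_{kl}\p_{j,l}$. Hence the constraint $L_m$ of colour $1$ becomes
$\mathcal D_mZ=-\frac18\delta_{m0}Z$, where $\mathcal D_m$ is the vector field on the
space of local data given by
\begin{gather*}
 \mathcal D_mS_1=z^{2m+1}\p_zS_1,\qquad
 \mathcal D_mW_{1j}=z^{2m+1}\p_zW_{1j}\quad(j\ne1),\\
 \mathcal D_mW_{11}=(z^{2m+1}\p_z+z'^{\,2m+1}\p_{z'})W_{11}
 +zz'\frac{z^{2m}-z'^{\,2m}}{z^2-z'^{\,2}} .
\end{gather*}
So $\mathcal D_m\cF_g=0$ for $g\ge2$. The last term above is the result of applying
$z^{2m+1}\p_z+z'^{\,2m+1}\p_{z'}$ to $\frac12\log\frac{z-z'}{z+z'}$. Thus the fields
$\mathcal D_m$ generate the action \eqref{Wtransf}. Since $\cF_g$ depends on finitely
many coefficients, and the group of jets of odd series $\phi$ is connected, the lemma
follows.
\end{proof}

\subsection{Legendre fields}

Let $M$ be an $N$-dimensional Frobenius manifold with metric $\eta$, unity $e$ and Euler
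vector field $E$. Let $U$ be the multiplication by $E$, and let $\mu$ be the
skew-symmetric part of $-\nabla E$. We assume that the eigenvalues $u_1,\dots,u_N$ of
$U$ are distinct, and choose orthonormal eigenvectors $f_1,\dots,f_N$. The equations
\begin{equation}\label{rec}
 r_{i,0}=f_i,\qquad (U-u_i)\,r_{i,m+1}=(\mu+m)\,r_{i,m},\qquad m\ge0,
\end{equation}
determine vector fields $r_{i,m}$ uniquely. The $f_i$-component of $r_{i,m}$, $m\geq1$,
is fixed by the solvability condition $\eta(f_i,(\mu+m)r_{i,m})=0$. In terms of
Givental's matrix $R$ we have $r_i(z):=\sum_m r_{i,m}z^m=R(-z)f_i$. For a vector field
$B$ we put
\begin{equation}\label{data}
\begin{gathered}
 S^B_i(z)=\sum_{m\ge0}\eta(r_{i,m},B)\frac{z^{2m+3}}{(2m+3)!!},\\
 \sum_{k,l\ge0}(2k+1)!!\,(2l+1)!!\,W^{ij}_{kl}z^kz'^{\,l}
 =\frac{\delta_{ij}-\eta(r_i(z),r_j(z'))}{z+z'} .
\end{gathered}
\end{equation}
The free energies of $M$ are given by Givental's formula
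\begin{equation}\label{Giv}
 \cF_g=\cF_g(S^e,W),\qquad g\ge2 .
\end{equation}
They do not depend on the order or the signs of the $f_i$. If $M$ is a quantum
cohomology, then the Taylor series of \eqref{Giv} at a semisimple point of the small
quantum cohomology is the genus $g$ Gromov--Witten potential \cite{Gi,Te}. Our
conventions are those of \cite{PPZ}.

Now let $B$ be a flat vector field that is an eigenvector of $\mu$. It is a
quasi-homogeneous Legendre field, and it is invertible where none of the functions
$\psi_i=\eta(f_i,B)$ vanishes. On this set the metric $\eta(B\cdot X,B\cdot Y)$, with
the same multiplication and Euler vector field, defines a Frobenius manifold $M_B$, the
Legendre transform of $M$. We use the following properties of it \cite{Du},
\cite[Sect.\,2]{LQZ}.
\begin{enumerate}
\item If $F(t)$ is the potential of $M$, then $\hat t_\alpha=B(\p F/\p t^\alpha)$ are
flat coordinates of $M_B$, and its potential satisfies
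$\p^2\hat F/\p\hat t^\alpha\p\hat t^\beta=\p^2F/\p t^\alpha\p t^\beta$.
\item The map $X\mapsto B\cdot X$ takes $\p/\p\hat t^\alpha$ to $\p/\p t^\alpha$. It
identifies the metric and the operators $U,\mu$ of $M_B$ with those of $M$.
\item The Legendre transform of $M_B$ with respect to $B^{-1}$ is $M$.
\end{enumerate}

\begin{lem}\label{lem:leg}
The free energies of $M_B$ are $\cF_g(S^B,W)$, with $S^B,W$ computed on $M$. The series
$S^B_i$ and $W_{ij}$ converge for small $z,z'$, locally uniformly on $M$. They depend
holomorphically on the point of $M$, also where $B$ is not invertible.
\end{lem}

\begin{proof}
By the second property, $X\mapsto B\cdot X$ identifies the solutions of \eqref{rec} on
the two manifolds. It takes $e$ to $B$, which gives the first assertion.

In the frame $f_j$ the matrix of $\mu$ has zero diagonal. The components of $r_{i,m+1}$
along $f_j$, $j\ne i$, are bounded by $K(m+1)\|r_{i,m}\|$, and the solvability condition
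expresses the remaining component through them. So $\|r_{i,m}\|\le K^mm!$. The
coefficient of $z^kz'^{\,l}$ in the last expression of \eqref{data} is an alternating
sum of terms $\eta(r_{i,m},r_{j,m'})$ with $m+m'=k+l+1$. It is therefore at most
$K^{k+l+1}k!\,l!$ in modulus. The constants depend only on upper bounds for $\mu$ and
$B$ in the frame $f_j$ and for $|u_i-u_j|^{-1}$. This proves the lemma.
\end{proof}

\subsection{Folds and the normal form}

\begin{defn}
A point $p_0\in M$ is a fold of the Legendre field $B$ if, at this point,
\[
 \psi_1=0,\qquad \eta(r_{1,1},B)\ne0,\qquad \psi_j\ne0\quad\text{for } j\neq1 .
\]
\end{defn}

At a fold $S_1=S_1^B$ vanishes to order exactly five in $z$. The following lemma is an
odd version of the normal form of Chester, Friedman and Ursell \cite{CFU}.

\begin{lem}\label{lem:nf}
For $p$ near a fold $p_0$ there exist a holomorphic function $\beta(p)$ and a
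holomorphic family $\phi(w;p)$ of odd functions on a fixed disc, with $\phi'(0;p)\ne0$,
such that
\begin{equation}\label{nf}
 S_1(\phi(w;p);p)=\frac{\beta w^3}{3}-\frac{w^5}5,\qquad \beta=\phi'(0)^3\,\psi_1 .
\end{equation}
\end{lem}

\begin{proof}
Taking a fifth root, we find an odd function $\phi_0$ with
$S_1(\phi_0(w);p_0)=-w^5/5$. Let $\mathcal O^-$ and $\mathcal O^+$ be the Banach spaces
of bounded odd and even holomorphic functions on a small disc. The map
\[
 (\phi,\beta,p)\longmapsto w^{-3}S_1(\phi(w);p)-\beta/3+w^2/5\ \in\mathcal O^+
\]
is holomorphic near $(\phi_0,0,p_0)\in\mathcal O^-\times\mathbb C\times M$ and vanishes
at this point. Its derivative there with respect to $(\phi,\beta)$ is
$(\dot\phi,\dot\beta)\mapsto-w\dot\phi/\phi_0'-\dot\beta/3$. This is an isomorphism from
$\mathcal O^-\times\mathbb C$ to $\mathcal O^+$, so the implicit function theorem gives
$\phi$ and $\beta$. The formula for $\beta$ follows from the coefficients of $w^3$.
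\end{proof}

When $\psi_1\ne0$, the function $S_1$ thus has exactly two small nonzero critical
points, $\pm z_*=\pm\phi(\sqrt\beta)$.

\begin{defn}
The action and the amplitude near a fold are
\begin{equation}\label{AC}
 \cA=2S_1(z_*),\qquad
 \cC=\rme^{2W_{11}(z_*,z_*)}\Bigl(-\frac{15\,\cA}{2z_*^2S_1''(z_*)}\Bigr)^{1/2},
\end{equation}
where we take the square root that tends to $1$ at the fold.
\end{defn}

At $w=\sqrt\beta$ the equation \eqref{nf} gives $\cA=\frac4{15}\beta^{5/2}$ and
$w^2\phi'(w)^2S_1''(z_*)=-2\beta^{5/2}$. On the diagonal the argument of the logarithm
in \eqref{Wtransf} is $w\phi'(w)/\phi(w)$. Therefore
\begin{equation}\label{ACnf}
 \beta^5=\kappa\cA^2,\qquad \cC=\exp\bigl(2\tilde W_{11}(\sqrt\beta,\sqrt\beta)\bigr),
 \qquad \kappa:=\frac{225}{16}.
\end{equation}
In particular $\cA^2$ and $\cC$ are holomorphic near $p_0$, and $\cC(p_0)=1$.

\begin{rmk}
Put $\lambda=u_1+z^2/2$. By \eqref{rec}, the vector
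$J=\sum_m r_{1,m}z^{2m+3}/(2m+3)!!$ solves the Fuchsian system
$(U-\lambda)\p_\lambda J=(\mu-\frac32)J$. So $\cA$ is twice a critical value of the
period $\eta(J,B)$.
\end{rmk}

\section{Estimates for graphs and intersection numbers}

\subsection{Sums over stable graphs}

For an integer $\chi\ge1$ we write $\Gamma_\chi=\Gamma(\chi-\frac12)$. For a composition
$\chi=\chi_1+\dots+\chi_V$ into positive parts we write
$\sm=\chi!/(\chi_1!\cdots\chi_V!)$.

\begin{lem}\label{lem:multi}
We have $\prod_v\Gamma_{\chi_v}\le K^V\Gamma_\chi/\sm$. For $V\ge2$, the sum of
$\sm^{-1/2}$ over the compositions of $\chi$ into $V$ parts is at most
$K^V\chi^{-1/2}$.
\end{lem}

\begin{proof}
The ratio of $\Gamma_\chi$ to $\chi!\,\chi^{-3/2}$ lies between two positive constants,
and $\prod\chi_v\ge\chi/V$. This gives the first inequality. In the sum
$\sum_{j=1}^{\chi-1}\binom\chi j^{-1/2}$, the terms with $\min(j,\chi-j)\le2$ contribute
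at most $4\chi^{-1/2}$, and the others at most $\chi\binom\chi3^{-1/2}$. This settles
$V=2$. The general case follows by induction, since $\sm$ is the product of
$\binom{\chi}{\chi_1}$ and the multinomial coefficient of $\chi_2,\dots,\chi_V$.
\end{proof}

\begin{lem}\label{lem:graphs}
Let $G$ run over the connected stable graphs of genus $g$ without legs that have $\ell$
edges and at least two vertices. Then
\[
 \sum_G\frac1{|\Aut G|}\prod_v\Gamma_{\chi_v}\le K^\ell\,\Gamma_{2g-2}\,g^{-1/2}.
\]
\end{lem}

\begin{proof}
Fix the number $V$ of vertices, $2\le V\le\ell+1$. Number the vertices and half-edges,
and count all pairings of the half-edges. This bounds the corresponding part of the sum
by
\[
 \sum_{(\chi_v),(n_v)}\frac{(2\ell-1)!!}{V!\prod_vn_v!}\prod_v\Gamma_{\chi_v}.
\]
Here $(\chi_v)$ is a composition of $2g-2$, and $(n_v)$ is a composition of $2\ell$ with
$n_v\le\chi_v+2$. Put $\nu_v=\max(n_v-2,0)$ and $\nu=\sum\nu_v$. Then $\nu_v\le\chi_v$
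and $2\ell\le\nu+2V\le6\ell$, so that
\[
 (2\ell-1)!!^{\,2}\le(\nu+2V)!\le3^{6\ell}\,\nu!\,V!^2 .
\]
A multinomial coefficient is nondecreasing in each of its parts. Hence
\[
 \frac{(2\ell-1)!!}{V!\prod n_v!}\le27^\ell\Bigl(\frac{\nu!}{\prod\nu_v!}\Bigr)^{1/2}
 \le27^\ell\,\sm^{1/2}.
\]
There are at most $4^\ell$ choices of $(n_v)$. We now apply both parts of Lemma
\ref{lem:multi} and sum over $V$.
\end{proof}

\subsection{The Painlev\'e I correlators}

For $\chi=2h-2+n\ge1$ we put
\[
 P_h(\bk)=\frac{\br{\bk,2^m}_h}{5^m\,m!},\qquad m=3h-3+n-|\bk|,
\]
where $2^m$ stands for $m$ entries equal to $2$. We set $P_h(\bk)=0$ if $m<0$, $h<0$,
$\chi\le0$, or some $k_j<0$. We also write $P_{h,n}=P_h(0^n)$ and $P_g=P_{g,0}$. Up to
elementary factors, the $P_g$ are the coefficients of a formal solution of the
Painlev\'e I equation \cite{IZ}. The known asymptotics of these coefficients
\cite{JK,Ka} (see also \cite{GLM,GYZ}) reads
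\begin{equation}\label{PI}
 P_g=\frac{3^{3g-3}}{(3g-3)!}\int_{\overline{\mathcal M}_{g,3g-3}}\prod_j\psi_j^2
 =\frac{\kappa^{g-1}\,\Gamma_{2g-2}}{2\pi\sqrt{30\pi}}\bigl(1+O(g^{-1})\bigr).
\end{equation}
All $P_g$ with $g\ge2$ are positive. Estimates related to the next lemma are proved in
\cite{GYZ}. The case that we need has a short direct proof.

\begin{lem}\label{lem:P}
For all $h,n$ with $\chi\ge1$ and all $\bk\in\mathbb Z_{\ge0}^n$ we have
\begin{equation}\label{Pbound}
 0\le P_h(\bk)\le P_{h,n}\le K^{n+1}\kappa^h\,\Gamma_\chi .
\end{equation}
For $g\ge2$, $\ell\ge1$ and $\bk\in\mathbb Z_{\ge0}^{2\ell}$ we have
\begin{equation}\label{Plimit}
 \Bigl|\frac{P_{g-\ell}(\bk)}{P_g}-4^\ell\Bigr|\le\frac{K^\ell(1+|\bk|)^2}{g}.
\end{equation}
\end{lem}

\begin{proof}
Let $\chi\ge2$. Replace $\bl$ by $(\bl,2^m)$ in \eqref{DVV} and divide by $5^mm!$. The
$m$ entries equal to $2$ contribute $P_h(k+1,\bl)$ to the first sum. A genus zero factor
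with fewer than three entries other than these vanishes for dimension reasons. We get
\begin{equation}\label{PDVV}
\begin{split}
 P_h(k,\bl)-P_h(k+1,\bl)={}&\sum_j(2l_j+1)P_h(k+l_j-1,\bl\setminus l_j)\\
 &+\frac12\sum_{k'+k''=k-2}\Bigl(P_{h-1}(k',k'',\bl)
 +\sum P_{h'}(k',\bl')P_{h''}(k'',\bl'')\Bigr).
\end{split}
\end{equation}
The right-hand side is nonnegative, so $P_h(\bk)$ is nonincreasing in each entry. This
also holds for $\chi=1$, where the nonzero values are $P_{0,3}=1$ and
$P_1(0)=P_1(1)=\frac18$. The case $k=0$ of \eqref{PDVV} and the dilaton equation give
\begin{equation}\label{Pn}
 P_{h,n+1}=P_h(1,0^n)=3(5h-5+2n)P_{h,n}.
\end{equation}
We have $3(5h-5+2n)\le15(\chi-\frac12)$ and $\Gamma_{\chi+1}=(\chi-\frac12)\Gamma_\chi$.
So \eqref{Pbound} follows from \eqref{PI} by induction on $n$.

In each term on the right of \eqref{PDVV} the values of $\chi$ add up to $\chi-1$. There
are $2^{n-1}$ splittings of $\bl$, and
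$\sum_{\chi'+\chi''=\chi-1}\Gamma_{\chi'}\Gamma_{\chi''}\le K\Gamma_{\chi-1}$ by Lemma
\ref{lem:multi}. So by \eqref{Pbound} the right-hand side is at most
$K^n(1+k+|\bl|)\kappa^h\Gamma_{\chi-1}$. Lowering the entries of $\bk$ to zero one step
at a time, we obtain
\[
 0\le P_{g-\ell,2\ell}-P_{g-\ell}(\bk)\le K^\ell(1+|\bk|)^2\kappa^g\Gamma_{2g-3}
 \le K^\ell(1+|\bk|)^2P_g/g .
\]
It remains to prove \eqref{Plimit} for $\bk=0$. If $g\ge9\ell^2$, then \eqref{PI} and
\eqref{Pn} give
\[
 \frac{P_{g-\ell,2\ell}}{P_g}
 =\frac{(15g)^{2\ell}}{\kappa^\ell(2g)^{2\ell}}\Bigl(1+O\Bigl(\frac{\ell^2}g\Bigr)\Bigr)
 =4^\ell\Bigl(1+O\Bigl(\frac{\ell^2}g\Bigr)\Bigr).
\]
If $g<9\ell^2$, then by \eqref{Pbound} the left-hand side of \eqref{Plimit} is at most
$K^\ell\le9\ell^2K^\ell/g$. This completes the proof.
\end{proof}

\section{Large genus asymptotics}

\subsection{Regular colours}

Fix $\Lambda\ge1$ and consider local data with $|W^{ij}_{kl}|\le\Lambda^{k+l+2}$. We call
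a colour $i$ regular if $|S_{i,k}|\le\Lambda^k$ for all $k$ and
$|3S_{i,1}|\ge\Lambda^{-1}$. Put
\[
 v_{h,n,i}=\sum_{\bk\in\mathbb Z_{\ge0}^n}\Lambda^{|\bk|+n}\,|\br{\bk}_{h,i}| .
\]
A coloured graph $G$ contributes to \eqref{graphsum} at most
$|\Aut G|^{-1}\prod_vv_{h_v,n_v,i_v}$ in modulus. The second bound below is of the type
proved in \cite{BEG}.

\begin{lem}\label{lem:reg}
For a regular colour we have $v_{h,n,i}\le K^\chi\Gamma_\chi$. If all colours are
regular, then $|\cF_g(S,W)|\le K^g\Gamma_{2g-2}$. Here $K$ depends only on $\Lambda$ and
$N$.
\end{lem}

\begin{proof}
A nonzero term of \eqref{vertex} satisfies
$|\bk|+\sum(l_j-1)=3h-3+n\le\frac32\chi$. So $h,n,m,|\bk|$ and $|\bl|$ are at most
$3\chi$, and there are at most $K^\chi$ such pairs $(\bk,\bl)$. By \eqref{Pbound},
\[
 \frac{\br{\bk,\bl}_h}{m!}=\frac{P_h(\bk,\bl)}{m!}\le K^\chi\frac{\Gamma_{\chi+m}}{m!}
 \le K^\chi\,2^{\chi+m}\,\Gamma_\chi .
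\]
This proves the first bound. A stable graph of genus $g$ has at most $3g-3$ edges and
$2g-2$ vertices, and there are $g+1$ graphs with one vertex. The second bound therefore
follows from \eqref{euler} and Lemma \ref{lem:graphs}.
\end{proof}

\subsection{The free energies near a fold}

\begin{thm}\label{thm:genus}
Let $p_0$ be a fold of the Legendre field $B$. There is a neighbourhood of $p_0$ in
which, for $\psi_1\ne0$, the free energies of $M_B$ satisfy
\begin{equation}\label{main1}
 \cF_g=P_g\,(\kappa\cA^2)^{1-g}\Bigl(\cC+O\bigl(|\psi_1|\,g^{-1/2}\bigr)\Bigr),
\end{equation}
uniformly in the point and in $g\ge2$. In particular,
\begin{equation}\label{main2}
 \cF_g=\frac{\cC}{2\pi\sqrt{30\pi}}\,\Gamma\bigl(2g-\tfrac52\bigr)\,\cA^{2-2g}
 \bigl(1+O(g^{-1/2})\bigr).
\end{equation}
\end{thm}

\begin{proof}
By Lemmas \ref{lem:inv}, \ref{lem:leg} and \ref{lem:nf} we have
$\cF_g=\cF_g(\tilde S,\tilde W)$ with $\tilde S_1=\beta w^3/3-w^5/5$. The functions
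$\tilde W_{ij}$ and $\tilde S_j$ are holomorphic and bounded on a fixed polydisc,
uniformly for $p$ near $p_0$. So we can fix $\Lambda$ such that
$|\tilde W^{ij}_{kl}|\le\Lambda^{k+l+2}$ and all colours $j\ne1$ are regular. The ratio
$|\beta/\psi_1|$ lies between two positive constants, and we can make $|\beta|$ as small
as we wish by shrinking the neighbourhood.

For the colour $1$ the sum \eqref{vertex} has a single term,
\begin{equation}\label{v1}
 \br{\bk}_{h,1}=\beta^{|\bk|-(5h-5+2n)}P_h(\bk).
\end{equation}
If $\Lambda|\beta|\le\frac12$, then \eqref{Pbound} yields for $i=1$
\begin{equation}\label{vall}
 v_{h,n,i}\le K^{n+1}\kappa^h\,\Gamma_\chi\,|\beta|^{-(5h-5+2n)} .
\end{equation}
Since $5h-5+2n\ge\chi$, Lemma \ref{lem:reg} shows that for small $\beta$ this bound
holds for the other colours as well. We now split \eqref{graphsum} into three parts and
compare each with $P_g\beta^{5-5g}$.

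\emph{Graphs with at least two vertices.} A graph with $\ell$ edges has at most
$N^{\ell+1}$ colourings, and $\sum h_v\le g$. By \eqref{euler}, \eqref{vall} and Lemma
\ref{lem:graphs}, this part is bounded by
\[
 \kappa^g|\beta|^{5-5g}\,\Gamma_{2g-2}\,g^{-1/2}\sum_{\ell\ge1}(K|\beta|)^\ell
 \le K\,P_g|\beta|^{5-5g}\cdot|\beta|\,g^{-1/2}.
\]

\emph{Graphs with one vertex of colour $j\ne1$.} By Lemma \ref{lem:reg} this part is at
most $K^{g-1}\Gamma_{2g-2}$. Its ratio to $P_g|\beta|^{5-5g}$ is at most
$(K|\beta|^5)^{g-1}=O(|\beta|/g)$.

\emph{Graphs with one vertex of colour $1$.} The graph with $\ell$ loops has
$2^\ell\ell!$ automorphisms. By \eqref{v1} this part equals
\[
 P_g\beta^{5-5g}\sum_{\ell\ge0}\frac1{2^\ell\ell!}\sum_{\bk}
 \frac{P_{g-\ell}(\bk)}{P_g}\prod_{j=1}^\ell\tilde W^{11}_{k_jk_j'}\beta^{k_j+k_j'+1},
 \qquad \bk=(k_1,k_1',\dots,k_\ell,k_\ell').
\]
We replace $P_{g-\ell}(\bk)/P_g$ by $4^\ell$, which is exact for $\ell=0$. By
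\eqref{Plimit} this changes the double sum by at most
$g^{-1}\sum_{\ell\ge1}(K|\beta|)^\ell=O(|\beta|/g)$. After the replacement the double
sum is $\exp(2\tilde W_{11}(\sqrt\beta,\sqrt\beta))$.

Adding the three parts and using \eqref{ACnf}, we arrive at \eqref{main1}. Formula
\eqref{main2} then follows from \eqref{PI}.
\end{proof}

\begin{rmk}
The Frobenius manifold enters this proof only through Lemma \ref{lem:leg}. The same
conclusion holds for any holomorphic family of convergent local data, near a point where
$S_1$ vanishes to order five and the other $S_j$ to order three.
\end{rmk}

\section{Example: plane curves of large genus}

\subsection{The quantum cohomology and its Legendre transform}

Let $M$ be the quantum cohomology of $\mathbb P^2$, with coordinates $t_0,t_1,t_2$ dual
to the basis $e,H,H^2$. The numbers $N_{g,d}$ are Gromov--Witten invariants \cite{Va}.
Put
\[
 \Phi_g(x)=\sum_{d\ge1}\frac{N_{g,d}}{(3d-1+g)!}\,\rme^{dx},\qquad \Phi=\Phi_0,
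 \qquad x=t_1+3\log t_2 .
\]
The potential and the Euler vector field are
\[
 F=\tfrac12(t_0^2t_2+t_0t_1^2)+t_2^{-1}\Phi(x),\qquad E=t_0\p_0+3\p_1-t_2\p_2,
\]
and for $g\ge2$ the genus $g$ Gromov--Witten potential is $t_2^{g-1}\Phi_g(x)$. The WDVV
equation reads $D\,\Phi'''=Q$, where
\[
 D=27+2\Phi'-3\Phi'',\qquad Q=6\Phi-33\Phi'+54\Phi''+(\Phi'')^2 .
\]

We need the following facts from \cite[Sect.\,3]{TW} and \cite[Sect.\,3.2]{Zi}. There is
$x_0\in\mathbb R$ such that the series $\Phi,\Phi',\Phi''$ converge for $\re x\le x_0$,
and $D(x_0)=0$. The series $27-D$ and $Q$ have positive coefficients. Hence the only
zeros of $D$ in this half-plane are $x_0+2\pi\rmi\mathbb Z$, and
\[
 Q_0:=Q(x_0)>0,\qquad 0<a_0:=\Phi''(x_0)<27 .
\]
Introduce a parameter $s$ by $dx/ds=D$. Then $x,\Phi,\Phi',\Phi''$ satisfy a polynomial
system of ODEs with $d\Phi''/ds=Q$. The point $x_0$ is reached at a finite value of $s$,
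say $s=0$, and the solution is holomorphic there. Since $dD/ds=-3Q_0$ at $s=0$, the
function
\[
 \xi=x_0-x=\tfrac32Q_0s^2+O(s^3)
\]
has a double zero. So $\sqrt\xi$, taken positive for real $x<x_0$, is a local coordinate
at $s=0$.

Put $a=\Phi''$, $b=6\Phi''-2\Phi'$ and $c=27\Phi''-27\Phi'+6\Phi$, so that $D=27+3a-b$.
At $t_0=0$, $t_2=1$ we have, in the basis $e,H,H^2$,
\begin{equation}\label{U}
 U=\begin{pmatrix}0&b&c\\3&a&b\\-1&3&0\end{pmatrix},\qquad
 \mu=\diag(-1,0,1),\qquad
 \eta=\begin{pmatrix}0&0&1\\0&1&0\\1&0&0\end{pmatrix}.
\end{equation}
The characteristic polynomial of $U$ is
$\Pi(\lambda)=\lambda^3-a\lambda^2+(c-6b)\lambda+b^2-ac-9c$. The values of
$\eta(e,U^ke)$ for $k=0,1,2$ are $0,-1,9$. At a point with distinct $u_i$ this gives the
first of the identities
\begin{equation}\label{psi}
 \eta(f_i,e)^2=\frac{a+9-u_i}{\Pi'(u_i)},\qquad \Pi(a+9)=D^2 ,
\end{equation}
and the second is checked directly.

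\begin{lem}\label{lem:simple}
The eigenvalues of $U$ are distinct for $\re x\le x_0$. The series $\Phi_g$ with $g\ge2$
converges for $\re x<x_0$, and its sum is \eqref{Giv} at $t_0=0$, $t_1=x$, $t_2=1$.
\end{lem}

\begin{proof}
From \eqref{U} we find $DH=E^2+9E+(c-3b)e$. For $\re x\ll0$ the roots of $\Pi$ are
asymptotic to the cube roots of $27\rme^x$, so they are distinct. There the eigenvalues
of multiplication by $H$ are $du_i/dx$, and we get
\[
 D\,\frac{du_i}{dx}=u_i^2+9u_i+c-3b .
\]
The discriminant $\Delta=\prod_{i<j}(u_i-u_j)^2$ therefore satisfies
$D\Delta'=(4a+54)\Delta$, and this identity persists for $\re x<x_0$. It follows that
$\Delta\ne0$ at each point of the closed half-plane where $D\ne0$. Near $s=0$ the
identity reads $d\Delta/ds=(4a+54)\Delta$, so $\Delta(x_0)\ne0$ too.

By homogeneity, and by the case $t_2=0$ of the small quantum cohomology, $U$ has distinct
eigenvalues on the whole domain $|t_2^3\rme^{t_1}|<\rme^{x_0}$. The function \eqref{Giv}
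is thus holomorphic on this domain. Its Taylor series in $t_2$ is $t_2^{g-1}\Phi_g(x)$,
which proves the second assertion.
\end{proof}

\begin{prop}\label{prop:fold}
The Legendre transform $\hat M=M_H$ extends holomorphically to a neighbourhood of the
point $p_0$ given by $t_0=0$, $t_2=1$, $s=0$. This point is a fold of the Legendre field
$B=H^{-1}$ of $\hat M$, and $\hat M_B=M$. On the curve $t_0=0$, $t_2=1$ the functions
$\cA^2$ and $\cC$ are holomorphic in $\sqrt\xi$ and real for $\xi>0$, and
\begin{equation}\label{Aexp}
 \cA^2=\frac{64}{25}\sqrt{6Q_0}\;\xi^{5/2}\bigl(1+\alpha\sqrt\xi+O(\xi)\bigr),\qquad
 \alpha=\frac{297-2a_0}{63}\sqrt{\frac6{Q_0}}>0 .
\end{equation}
\end{prop}

\begin{proof}
All second derivatives of $F$ are holomorphic functions of $(t_0,t_2,s)$ near $p_0$.
Among them are the flat coordinates of $\hat M$,
\[
 \hat t_0=x-3\log t_2,\qquad \hat t_1=t_0+a/t_2,\qquad \hat t_2=b/(2t_2^2).
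\]
At $p_0$ we have $dx/ds=0$, $da/ds=Q_0$ and $db/ds=6Q_0$. The Jacobian of these
coordinates with respect to $(t_0,t_2,s)$ is therefore $9Q_0\ne0$. In particular $H$ is
invertible near $p_0$ for $s\neq0$. The second derivatives of $\hat F$ are those of $F$,
so $\hat F$ extends holomorphically to $p_0$. The WDVV equations and the
quasi-homogeneity extend by continuity. On the curve $t_0=0$, $t_2=1$ the tensors
$U,\mu,\eta$ of $\hat M$ are given in its flat frame by \eqref{U}, and $B=(1,0,0)$.

By Lemma \ref{lem:simple} and \eqref{psi}, exactly one eigenvalue $u=u_1$ equals $a+9$
at $p_0$. At this point $\psi_1=0$ and $\psi_2\psi_3\ne0$. Moreover $b=3u$, and we can
take $f_1=(3,1,0)$. Put
\[
 \omega=a+9-u,\qquad T=u^2+c,\qquad \varepsilon=D/Q_0=\sqrt{6\xi/Q_0}+O(\xi).
\]
A direct calculation gives $(a+9)^2+c=Q+3D$, and $\Pi'(u)=T=Q_0$ at $p_0$. By
\eqref{psi} we then have
\[
 \omega=D\varepsilon+O(\varepsilon^3),\qquad T=Q+3D+O(\varepsilon^2).
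\]

Write vectors as $r=(r^{(0)},r^{(1)},r^{(2)})$, so that $\eta(r,B)=r^{(2)}$. The first
and the last rows of an equation $(U-u)r=w$ imply
\begin{equation}\label{lin}
 T\,r^{(2)}=w^{(0)}-u\,w^{(2)}+(D-3\omega)\,r^{(1)} .
\end{equation}
We apply this to \eqref{rec}, with the notation $y_m=\eta(r_{1,m},B)$.

For $r=f_1$ we have $w=0$, so $y_0=\varepsilon+O(\varepsilon^2)$. The normalization
$\eta(f_1,f_1)=1$ then gives $f_1^{(1)}=1-3\varepsilon+O(\varepsilon^2)$, and
\eqref{lin} becomes
\[
 y_0=\frac DT\bigl(1-6\varepsilon+O(\varepsilon^2)\bigr).
\]
For $r=r_{1,1}$ we have $w=\mu f_1$, and $w^{(0)}-uw^{(2)}=-3f_1^{(1)}$ by the last row
of $Uf_1=uf_1$. So $y_1=-3/Q_0\ne0$ at $p_0$, and $p_0$ is a fold. The condition
$\eta(f_1,(\mu+1)r_{1,1})=0$ gives $r_{1,1}^{(1)}=18/Q_0$ at $p_0$. Using \eqref{lin}
again, for $r_{1,1}$ and for $r_{1,2}$, we obtain
\[
 y_1=-\frac3T\bigl(1-9\varepsilon+O(\varepsilon^2)\bigr),\qquad
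 y_2=\frac{6u}{Q_0^2}+O(\varepsilon).
\]

We have $S_1=y_0z^3/3+y_1z^5/15+y_2z^7/105+\cdots$. The first two terms have their
critical points at $z^2=-3y_0/y_1$. Treating the third term as a perturbation, we find
\[
 \cA^2=\frac{48}{25}\,\frac{y_0^5}{(-y_1)^3}
 \Bigl(1+\frac{9y_0y_2}{7y_1^2}+O(\varepsilon^2)\Bigr)
 =\frac{16D^5}{225\,T^2}\Bigl(1+\frac{6a_0+33}{7}\,\varepsilon+O(\varepsilon^2)\Bigr).
\]
The functions $\Phi$ and $\Phi'$ are constant up to $O(\varepsilon^2)$. Hence
$a=a_0-D/3+O(\varepsilon^2)$ and $Q=Q_0-(18+\frac23a_0)D+O(\varepsilon^2)$. Together with
$D\,dD/d\xi=3Q-2aD$ this yields
\[
 T=Q_0\bigl(1-(15+\tfrac23a_0)\varepsilon+O(\varepsilon^2)\bigr),\qquad
 D^2=6Q_0\xi\bigl(1-(12+\tfrac89a_0)\varepsilon+O(\varepsilon^2)\bigr).
\]
Substitution gives \eqref{Aexp}. For small $\xi>0$ the eigenvalue $u$ and the vectors
$r_{1,m}$ are real, and so are $\cA^2$ and $\cC$. This finishes the proof.
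\end{proof}

\subsection{The asymptotic formula}

We regard $\cA>0$ and $\cC$ as functions of $x$ on a short interval $(x_0-\delta,x_0)$.

\begin{thm}\label{thm:plane}
There exist $\delta,\theta_0>0$ with the following property. For all integers $g,d$ with
$2\le g\le\theta_0d$, the equation $(2g-2)\cA'(x)+d\,\cA(x)=0$ has a unique solution
$x\in(x_0-\delta,x_0)$, and
\begin{equation}\label{main3}
 \frac{N_{g,d}}{(3d-1+g)!}=
 \frac{\cC(x)\,\Gamma(2g-\frac52)\,\cA(x)^{2-2g}\,\rme^{-dx}}
      {4\pi^2\sqrt{30(g-1)\,|(\log\cA)''(x)|}}\,\bigl(1+O(g^{-1/2})\bigr).
\end{equation}
The implied constant is independent of $g$ and $d$.
\end{thm}

\begin{proof}
Put $\gamma=g-1$ and $L(\xi)=-\log\cA^2$. By \eqref{Aexp},
\begin{equation}\label{L}
 L(\xi)=L_0-\tfrac52\log\xi+\rho(\sqrt\xi),\qquad
 L_0=-\log\bigl(\tfrac{64}{25}\sqrt{6Q_0}\bigr),
\end{equation}
where $\rho(\sigma)=-\alpha\sigma+O(\sigma^2)$ is holomorphic, and real for real
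$\sigma$. In particular $\xi L'=-\frac52+O(\sqrt\xi)$ and
$\xi^2L''=\frac52+O(\sqrt\xi)$. We first choose $\delta$ small, and then $\theta_0$
small in terms of $\delta$. The equation in the theorem is $\gamma L'(\xi)+d=0$. It has a
unique solution $\xi_*\in(0,\delta)$, and
\begin{equation}\label{xi}
 \xi_*=\xi_0\bigl(1+O(\sqrt{\xi_0})\bigr),\qquad \xi_0=\frac{5\gamma}{2d}.
\end{equation}

By Lemma \ref{lem:simple} we may extract the coefficient of $\Phi_g$ by integrating over
the segment $\xi=\xi_*(1+\rmi\tau)$, $|\im\xi|\le\pi$. This gives
\begin{equation}\label{cauchy}
 \frac{N_{g,d}}{(3d-1+g)!}=
 P_g\kappa^{-\gamma}\,\rme^{\gamma L(\xi_*)+d\xi_*-dx_0}\,
 \frac{\xi_*}{2\pi}\,(I_1+I_2),
\end{equation}
where $I_1$ and $I_2$ are the integrals of
\[
 \frac{\Phi_g(x_0-\xi)\,\rme^{\rmi d\xi_*\tau}}{P_g\kappa^{-\gamma}\rme^{\gamma L(\xi_*)}}
 \,d\tau
\]
over the parts $|\xi|\le\delta$ and $|\xi|\ge\delta$ of the segment.

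Consider the compact set $0\le\re\xi\le\delta$, $|\im\xi|\le\pi$, $|\xi|\ge\delta$. On it
the matrix $U$ is continuous with distinct eigenvalues, and $D\ne0$. By \eqref{psi} and
the proof of Lemma \ref{lem:leg}, all colours are regular there, with a constant
$\Lambda$ that depends on $\delta$ only. So $|\Phi_g|\le K^\gamma\Gamma_{2g-2}$ by Lemma
\ref{lem:reg}. With \eqref{PI} and \eqref{L} we obtain, for small $\theta_0$,
\begin{equation}\label{I2}
 |I_2|\le\xi_*^{-1}\bigl(K\xi_*^{5/2}\bigr)^\gamma
 \le\bigl(K\xi_*^{3/2}\bigr)^\gamma\le2^{-\gamma}.
\end{equation}

For $|\xi|\le\delta$ we use Proposition \ref{prop:fold} and \eqref{main1}. They give
\begin{equation}\label{I1}
\begin{gathered}
 I_1=\int\rme^{\gamma\Psi(\tau)}
 \Bigl(\cC(\xi)+O\bigl(|\xi|^{1/2}g^{-1/2}\bigr)\Bigr)d\tau,\\
 \Psi(\tau)=L(\xi)-L(\xi_*)-\rmi\tau\xi_*L'(\xi_*).
\end{gathered}
\end{equation}
The function $\re\bigl(\rho(\sqrt\xi)-\rho(\sqrt{\xi_*})\bigr)$ is even in $\tau$. It is
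$O(\sqrt\delta\,\tau^2)$ for $|\tau|\le1$ and $O(\sqrt\delta)$ for $|\tau|\ge1$. For small
$\delta$ it is therefore at most $\frac14\log(1+\tau^2)$, and \eqref{L} shows that
\begin{equation}\label{dom}
 \bigl|\rme^{\gamma\Psi(\tau)}\bigr|\le(1+\tau^2)^{-\gamma}.
\end{equation}
So the range $|\tau|\ge1$ contributes $O(2^{-\gamma})$. For $|\tau|\le1$ we have,
uniformly in $\xi_*$,
\[
 \Psi(\tau)=-\tfrac12\xi_*^2L''(\xi_*)\tau^2+O(|\tau|^3),\qquad
 \cC(\xi)=\cC(\xi_*)+O(|\tau|).
\]
By \eqref{dom}, the integrand differs there from
$\cC(\xi_*)\exp(-\frac12\gamma\xi_*^2L''(\xi_*)\tau^2)$ by at most
$K(\gamma|\tau|^3+|\tau|+g^{-1/2})\rme^{-\gamma\tau^2/2}$. Consequently
\[
 I_1+I_2=\cC(\xi_*)\sqrt{\frac{2\pi}{\gamma\,\xi_*^2L''(\xi_*)}}\,
 \bigl(1+O(g^{-1/2})\bigr).
\]
We insert this and \eqref{PI} into \eqref{cauchy}. Since $L''=2|(\log\cA)''|$, the result
is \eqref{main3}.
\end{proof}

In particular, if $d\to\infty$ and $g/d\to\theta\in(0,\theta_0)$, then
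\[
 \frac1d\log\frac{N_{g,d}}{(3d+g)!\,(2g)!}\ \longrightarrow\
 \min_{x_0-\delta<x<x_0}\bigl(-x-2\theta\log\cA(x)\bigr).
\]

Finally, we determine how far the fixed genus law extends. Put
\[
 A_g=\frac{P_g\,(36\sqrt{6Q_0})^{1-g}}{\Gamma(\frac52(g-1))},\qquad
 R_{g,d}=\frac{N_{g,d}}{(3d-1+g)!\,A_g\,\rme^{-dx_0}d^{(5g-7)/2}} .
\]

\begin{cor}\label{cor}
There are constants $g_0$ and $\theta_0>0$ such that, for $g_0\le g\le\theta_0d$,
\begin{equation}\label{ratio}
 \log R_{g,d}=-\frac{\sqrt{15}\,(297-2a_0)}{63\sqrt{Q_0}}\,\frac{g^{3/2}}{d^{1/2}}
 +O\Bigl(\frac{g^2}{d}+\frac1{\sqrt g}\Bigr).
\end{equation}
If $d\to\infty$ and $2\le g\le\theta_0d$, then $R_{g,d}\to1$ if and only if
$g=o(d^{1/3})$.
\end{cor}

\begin{proof}
Put $\nu=\frac52\gamma=d\xi_0$. The function $\gamma L(\xi)+d\xi$ is stationary at
$\xi_*$, and its second derivative is $O(\gamma\xi_0^{-2})$ between $\xi_*$ and $\xi_0$.
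By \eqref{xi} its values at these two points differ by $O(\gamma\xi_0)$. Therefore
\[
 \gamma L(\xi_*)+d\xi_*=\gamma L_0-\nu\log\xi_0+\nu-\alpha\gamma\sqrt{\xi_0}
 +O(\gamma\xi_0).
\]
We also have $\cC(\xi_*)=1+O(\sqrt{\xi_0})$,
$\gamma L''(\xi_*)=\nu\xi_0^{-2}(1+O(\sqrt{\xi_0}))$ and
$\kappa\rme^{-L_0}=36\sqrt{6Q_0}$. By Stirling's formula,
\[
 \frac{d^{\nu-1}}{\Gamma(\nu)}=
 \frac{\xi_0^{-\nu}\rme^\nu}{\sqrt{2\pi\nu\xi_0^{-2}}}\bigl(1+O(g^{-1})\bigr).
\]
Comparing with \eqref{cauchy}, we get for large $g$
\[
 \log R_{g,d}=-\alpha\gamma\sqrt{\xi_0}+O\bigl(\gamma\xi_0+\sqrt{\xi_0}+g^{-1/2}\bigr).
\]
Since $\sqrt{g/d}\le g^2/d+1/g$, this is \eqref{ratio}.

For small $\theta_0$ the term $O(g^2/d)$ in \eqref{ratio} is at most half of the leading
term in modulus, and the coefficient of the latter is not zero. This proves the last
assertion along sequences with $g\to\infty$.

Now let $g$ be fixed and $d\to\infty$. Then $I_2\to0$ by \eqref{I2}. By \eqref{I1},
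\eqref{dom} and dominated convergence,
\[
 \frac{I_1}{2\pi}\longrightarrow\frac1{2\pi}\int_{\mathbb R}
 \frac{\rme^{\rmi\nu\tau}\,d\tau}{(1+\rmi\tau)^{\nu}}
 =\frac{\rme^{-\nu}\nu^{\nu-1}}{\Gamma(\nu)} .
\]
So $R_{g,d}\to1$ by \eqref{cauchy}; this is the leading term of the fixed genus expansion
of \cite{GTX}. A general sequence is reduced to these two cases by passing to
subsequences.
\end{proof}

\section{Conclusion}

We have determined the large genus asymptotics of the free energies of a semisimple
Frobenius manifold near a fold, and from it the number of plane curves whose genus grows
at most like a small multiple of the degree. Two changes of variables make this possible.
A Legendre transformation shows that the edge weights of Givental's formula are regular
at the fold. A change of the spectral parameter then puts the whole exponential
dependence on the genus into a single vertex.

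Both results are local. The action $\cA$ is a critical value of a period, so it can be
continued away from the fold, and one may ask whether \eqref{main3} holds for every fixed
ratio $g/d$. Our estimates do not decide this, because they require $\beta$ to be small.
Formula \eqref{main2} shows that near a fold the Borel transform of
$\sum_{g\ge2}\varepsilon^{2g-2}\cF_g$ has radius of convergence $|\cA|$. Its analytic
continuation beyond this disc, which is predicted by resurgence, remains to be
established.

\end{document}
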